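\documentclass[draftclsnofoot, onecolumn]{IEEEtran}

\usepackage{amsfonts, amssymb, amsthm, mathtools}
\usepackage[capitalize]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Algebraic Geometry Codes with Good Duals and Good Squares over Every Finite Field}
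\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we construct over every finite field a family of linear codes such that the codes, their duals, their squares under the star product, and the duals of the squares are all asymptotically good. Such families were known only over fields that are large enough for algebraic geometry (AG) codes, and the binary case was open. Our construction, which we call the TwinCurve code, involves a table resembling the pole number tables used in secure distributed matrix multiplication. Taking traces to a small field creates products twisted by the Frobenius map, and some of these have too many poles on a single curve. We use two curves, defined over different fields and acted on by the same group, so that every twisted product has few poles on one of them. One curve has $p$-rank zero and the other is ordinary, which makes the dual distance linear in the length.
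\end{abstract}

\section{Introduction}

Multiplicative linear secret sharing was introduced by Cramer, Damg{\aa}rd and Maurer in \cite{cdm} as a way to compute on data that is divided among several parties. If the shares form a codeword of a linear code $\cC$, then their products form a codeword of the \emph{square} $\cC^{\star 2}$, the span of all componentwise products of two codewords. The minimum distance of the dual $\cC^\perp$ governs how many shares are independent, and that of $\cC^{\star 2}$ governs how many wrong products can be corrected. This leads to the following question: \emph{for which $q$ is there a family of codes over $\F_q$ such that $\cC$, $\cC^\perp$ and $\cC^{\star 2}$ are all asymptotically good?} Random codes do not help, since the square of a random code of positive rate is the whole space \cite{ccmz}.

For large $q$, a positive answer is given by \emph{algebraic geometry (AG) codes}, as in the work of Chen and Cramer \cite{cc}. The torsion limits of Cascudo, Cramer and Xing \cite{ccx} extend this method to $q = 8, 9$ and $q \geq 16$. It needs curves with more rational points than their genus, so the Drinfeld--Vl{\u a}du{\c t} bound prevents it from reaching $q \leq 4$. The usual way to smaller fields is concatenation. It was applied to secret sharing in \cite{cccx}, and Randriambololona used it in \cite{rand13} to obtain good codes with good squares over every finite field. However, each parity check of the inner code is a dual codeword of bounded weight. To the best of our knowledge, the question has remained open for the smallest fields, and in particular for $\F_2$. We refer to \cite{rand15} for a survey on powers of codes.

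The same two requirements appear in secure distributed matrix multiplication, where the masks must be independent and the product code must be small. Makkonen, Sa{\c c}{\i}kara and Hollanti met them in \cite{msh} by choosing a curve for the behavior of its pole numbers, and by reading the size of the product from a \emph{pole number table}. We borrow this name for a table that bounds the number of poles of products in our construction.

\subsection{Contributions and Related Work}

We answer the question for every prime power $q$. More precisely, \cref{thm:main} gives a constant $\delta > 0$ and arbitrarily long codes $\cC$ over $\F_q$ such that $\cC$, $\cC^\perp$, $\cC^{\star 2}$ and $(\cC^{\star 2})^\perp$ all have rate and relative minimum distance at least $\delta$. We keep only one trace symbol from each coordinate of a code over an extension field, which preserves the dual distance. The square then involves the twisted products $fg^{q^j}$. Our pole number table has a column for each twist $j$ and a row for each of two curves, and the curves are chosen so that every column contains a small entry. The code lives on the product of the two curves modulo a common group. The constant $\delta$ is very small, and the trace symbols are chosen at random.

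Several ingredients come from earlier work. Twisted products are from \cite{rand13}. The quotient by a common group is the balanced or lifted product from quantum coding theory \cite{be,pk}. Our bound on the dual distance is an elementary argument in the spirit of Reider's method \cite{reider}, and it is related to product expansion, which is studied for AG codes in \cite{dh}. \Cref{lem:different} follows Fontaine's approach to bounding ramification \cite{fontaine}. Our second curve is a form of a Drinfeld modular curve, closely related to the Garcia--Stichtenoth tower \cite{gs,elkies}, whose $p$-rank was studied in \cite{ccx}. We prove all that we need about both curves. Finally, good binary triorthogonal codes were recently obtained in \cite{sj}. Triorthogonality is a parity condition on products, and it does not require the square to have large minimum distance.

\subsection{Organization}

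\Cref{sec:prelim} collects the background on codes, curves and Frobenius equations. \Cref{sec:two} introduces the pole number table of a pair of curves and shows that a suitable pair yields the desired codes. Such pairs are constructed in \cref{sec:construction}, and \cref{sec:comparison} compares the result with earlier ones.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is the characteristic of $\F_q$ and $\Fbar$ is its algebraic closure. Our reference for function fields is \cite{stichtenoth}.

\subsection{Star Products and Dual Codes}

We write $c \star c'$ for the componentwise product, $c^k$ for the componentwise $k$th power, and $d(\cC)$ for the minimum distance. A family of codes of growing length is \emph{asymptotically good} if its rate and relative minimum distance are bounded away from zero. Recall that $d(\cC^\perp) > k$ if and only if $\cC$ projects onto $\F_q^k$ on every set of $k$ coordinates.

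\begin{lemma}\label{lem:four}
If $d(\cC^\perp) \geq d$ and $d(\cC^{\star 2}) \geq d$ for an integer $d \geq 2$, then $\cC$, $\cC^\perp$, $\cC^{\star 2}$ and $(\cC^{\star 2})^\perp$ all have minimum distance at least $d$ and dimension at least $d - 1$.
\end{lemma}

\begin{proof}
The words $c$ and $c \star c$ have the same support, so $d(\cC) \geq d$. The code $\cC$ projects onto any $d - 1$ coordinates, hence so does $\cC^{\star 2}$. Thus all four distances are at least $d$. Each of the four codes is the dual of another one, so it projects onto $d - 1$ coordinates.
\end{proof}

\subsection{Curves and Algebraic Geometry Codes}

Curves are smooth, projective and geometrically irreducible. For a divisor $D$ on a curve of genus $g$, the Riemann--Roch space $\cL(D)$ has dimension $\ell(D)$. If $\deg D \geq 2g - 1$, then $\ell(D) = \deg D + 1 - g$ and $H^1(\cO(D)) = 0$. Let $\cP$ be a set of rational points outside the support of an effective divisor $D$. Evaluating $\cL(D)$ on $\cP$ gives the AG code $\cC_\cL(\cP, D)$, which has dimension at most $\deg D + 1$ and minimum distance at least $\lvert \cP \rvert - \deg D$.

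A nonconstant function of degree $k$ on a curve over $\F_Q$ takes each value at most $k$ times. Therefore, on a curve with at least $m$ rational points,
\begin{equation}\label{eq:gonality}
    \deg E < \frac{m}{Q + 1} \quad \text{implies} \quad \ell(E) \leq 1
\end{equation}
for every divisor $E$ defined over $\F_Q$.

The \emph{$p$-rank} of a curve is the dimension over $\F_p$ of the group of geometric $p$-torsion points of its Jacobian. The curve is \emph{ordinary} if its $p$-rank equals its genus. Being ordinary and having $p$-rank zero are both inherited by isogeny factors. Hence there is no nonzero homomorphism from a Jacobian of $p$-rank zero to an ordinary one.

\begin{theorem}[Deuring--Shafarevich formula, \cite{subrao,crew}]\label{thm:DS}
Let $Y \to \PP^1$ be a Galois cover over $\Fbar$ whose group is a $p$-group of order $m$, and let $e_P$ be the ramification index over $P \in \PP^1$. Then the $p$-rank of $Y$ is $1 + m \bigl( -1 + \sum_P (1 - 1/e_P) \bigr)$.
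\end{theorem}

For divisors $E_i$ on curves $Y_i$ of genus $g_i$, we put $E_1 \boxplus E_2 = E_1 \times Y_2 + Y_1 \times E_2$. By the K\"unneth formula, $\cO(E_1 \boxplus E_2)$ has space of sections $\cL(E_1) \otimes \cL(E_2)$, and it has no higher cohomology if $\deg E_i \geq 2g_i - 1$ for $i = 1, 2$.

\begin{theorem}[{\cite[Corollary 6.3]{milne}}]\label{thm:pic}
Suppose that there is no nonzero homomorphism over $\Fbar$ from the Jacobian of $Y_1$ to that of $Y_2$. Then every divisor on $Y_1 \times Y_2$ is linearly equivalent over $\Fbar$ to a divisor $E_1 \boxplus E_2$.
\end{theorem}

\subsection{Frobenius Equations}

Let $h$ be a power of $p$ and let $R = \F_h[T]/(T^n)$. For a polynomial or a matrix $X$ in the variable $T$, we obtain $X^{(h)}$ by raising every coefficient to the power $h$ and leaving $T$ fixed.

\begin{lemma}\label{lem:lang}
Let $K = \F_{h^d}(z)$ and let $M \equiv I \pmod T$ be a $2 \times 2$ matrix over $K[T]/(T^n)$.
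\begin{enumerate}
    \item The equation $X^{(h)} = MX$ has a solution $X \equiv I \pmod T$ with separable coefficients. Its solutions are the matrices $X\gamma$ with $\gamma$ over $R$.
    \item The field $K(X)$ generated by the coefficients of $X$ is Galois over $K$. The map $\sigma \mapsto X^{-1}\sigma(X)$ embeds its Galois group in the $p$-group of matrices over $R$ that are congruent to $I$ modulo $T$.
    \item A place $P$ at which $M$ has no pole is unramified. If $P$ is also rational and $M(P)^{(h^{d-1})} \cdots M(P)^{(h)} M(P) = I$, then $P$ splits completely.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of $T^i$ satisfy $X_i^{(h)} - X_i = \sum_{j < i} M_{i-j}X_j$. These Artin--Schreier equations can be solved in turn, and they are unramified where $M$ is regular. If $X'$ is another solution, then $X^{-1}X'$ is fixed by the $h$th power map. This proves everything except the last claim. Under its hypothesis, the reduction $\bar{X}$ at a place above $P$ satisfies $\bar{X}^{(h^d)} = \bar{X}$. The Frobenius element therefore corresponds to a matrix $\gamma$ with $\bar{X}\gamma = \bar{X}$, so it is trivial.
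\end{proof}

The next lemma bounds the ramification of such equations independently of the number of unknowns. The valuation of a vector or a matrix is the least valuation of an entry.

\begin{lemma}\label{lem:different}
Let $K = \Fbar((u))$ with $v(u) = 1$, let $r > 1$ be a power of $p$, and let $b \geq 0$ be an integer. Let $H$ be an invertible matrix over $K$ with $v(H), v(H^{-1}) \geq -b$. Suppose that the solutions of $\mathbf{x}^{(r)} = H\mathbf{x}$ generate a separable extension $L/K$ of degree $e$. Then the different exponent of $L/K$ is at most $(4b + 2)e$.
\end{lemma}

\begin{proof}
The equations $\mathbf{x}^{(r)} = H\mathbf{x}$ and $\mathbf{x} = H^{-1}\mathbf{x}^{(r)}$ give $-b \leq v(\mathbf{x}) \leq b$ for every nonzero solution. The solutions form an additive group, which is finite by the Jacobian criterion. Write $L = \Fbar((\pi))$. The different exponent $d$ is the order of $du/d\pi$ in $\pi$.

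Choose $j \in \{(4b+2)e, (4b+2)e + 1\}$ prime to $p$, and put $u_1 = u + \pi^j$ and $K_1 = \Fbar((u_1))$. Then $[L : K_1] = e$. The isomorphism $K \to K_1$ with $u \mapsto u_1$ sends $H$ to a matrix $H_1$ with $v(H_1^{-1}) \geq -b$ and $v(H - H_1) \geq 3b + 1$. For a solution $\mathbf{x}$ of the original system, the map
\begin{equation*}
    \mathbf{y} \mapsto H_1^{-1}\bigl(\mathbf{y}^{(r)} + (H - H_1)\mathbf{x}\bigr)
\end{equation*}
is a contraction of the set of vectors over $L$ with $v(\mathbf{y}) \geq b + 1$. Its fixed point satisfies $(\mathbf{x} + \mathbf{y})^{(r)} = H_1(\mathbf{x} + \mathbf{y})$. Distinct $\mathbf{x}$ give distinct vectors $\mathbf{x} + \mathbf{y}$, since their differences have valuation at most $b$.

The two systems have equally many solutions, so all solutions of the new one lie in $L$. They generate an extension of $K_1$ isomorphic to $L/K$, and this extension is $L$ by its degree. Hence $du_1/d\pi = du/d\pi + j\pi^{j-1}$ also has order $d$. This is impossible if $d \geq j$.
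\end{proof}

\section{Using Pole Numbers on Two Curves}\label{sec:two}

Fix an integer $s \geq 1$ and put
\begin{equation*}
    r = q^s, \qquad h = r^2, \qquad Q = r^4.
\end{equation*}
We will build a code over $\F_Q$ and take traces to $\F_q$. The following example shows what goes wrong with one curve.

\begin{example}\label{ex:one}
A product of two traces $\Tr(af)\Tr(ag)$ involves the functions $fg^{q^j}$ for $0 \leq j \leq 2s$. For $f, g \in \cL(D)$, these lie in $\cL((1 + q^j)D)$. To bound the dual distance by the Riemann--Roch theorem, we need $\deg D$ to be at least the genus. A curve over $\F_Q$ of large genus has at most about $q^{2s}$ rational points per unit of genus. Hence, for $j = 2s$, the number of poles exceeds the number of points, and the AG bound gives nothing.
\end{example}

On a curve over the subfield $\F_h$, the twist $j = 2s$ acts trivially on the rational points. We therefore use one curve over each field.

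\begin{definition}\label{def:twin}
A \emph{twin pair} of order $m$ with constant $c$ consists of a group $\Gamma$ of order $m$ acting on a curve $Y_1$ over $\F_h$ and on a curve $Y_2$ over $\F_Q$. Each $Y_i$, of genus $g_i$, comes with a set $\cP_i$ of rational points and a $\Gamma$-invariant effective divisor $A_i$ with support disjoint from $\cP_i$, all defined over its own field. We require the following.
\begin{enumerate}
    \item[(T1)] Each $\cP_i$ is a nonempty union of at most $Q$ free orbits of $\Gamma$.
    \item[(T2)] We have $\deg A_i \geq 2g_i + m$ for $i = 1, 2$.
    \item[(T3)] We have $\deg A_1 \leq c\lvert \cP_1 \rvert / r$ and $\deg A_2 \leq c \lvert \cP_2 \rvert / r^2$.
    \item[(T4)] There is no nonzero homomorphism over $\Fbar$ from the Jacobian of $Y_1$ to that of $Y_2$.
\end{enumerate}
\end{definition}

Fix a twin pair, and regard both curves as curves over $\F_Q$. The group acts diagonally on $Y_1 \times Y_2$. Let $\Omega = (\cP_1 \times \cP_2)/\Gamma$, a set of size $N = \lvert \cP_1 \rvert \lvert \cP_2 \rvert / m$. We define $\widehat{\cC} \subseteq \F_Q^\Omega$ by evaluating the $\Gamma$-invariant functions in $\cL(3A_1) \otimes \cL(3A_2)$ on $\Omega$.

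\subsection{The Dual Distance}

\begin{theorem}\label{thm:dual}
The code $\widehat{\cC}$ projects onto every set of fewer than $m/(Q+1)$ coordinates.
\end{theorem}

\begin{proof}
Let $S \subseteq \cP_1 \times \cP_2$ be the union of the corresponding orbits, so that $\lvert S \rvert < m^2/(Q+1)$. It suffices to show that $\cL(3A_1) \otimes \cL(3A_2)$ maps onto $\F_Q^S$. Indeed, suppose that $f$ equals $1$ at one point of $S$ and $0$ at the others. Then $\sum_{\gamma \in \Gamma} \gamma f$ is invariant, and it equals $1$ on one orbit and $0$ on the other orbits in $S$. Surjectivity may be checked over $\Fbar$.

Let $V \subseteq \cL(A_1) \otimes \cL(A_2)$ be the space of functions vanishing on $S$. By (T2) we have $\ell(A_i) > m$, so
\begin{equation*}
    \dim V \geq \ell(A_1)\ell(A_2) - \lvert S \rvert > 0.
\end{equation*}
Let $Z$ be the fixed divisor of $V$, that is, the largest effective divisor contained in $(f) + A_1 \boxplus A_2$ for all nonzero $f \in V$. It is $\Gamma$-invariant and defined over $\F_Q$.

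We first show that $Z$ avoids $S$. By (T4) and \cref{thm:pic}, $Z$ is linearly equivalent to some $E_1 \boxplus E_2$. Restricting $\cO(Z)$ to fibers over rational points shows that the $E_i$ can be taken over $\F_Q$. They can also be taken effective, since $\ell(E_1)\ell(E_2) > 0$. The space $V$ embeds in $\cL(A_1 - E_1) \otimes \cL(A_2 - E_2)$. By (T2), each of the first $m$ points removed from $A_1$ lowers $\ell(A_1)$ by one. Hence
\begin{equation*}
    \ell(A_1)\ell(A_2) - \lvert S \rvert \leq \bigl(\ell(A_1) - \min\{\deg E_1, m\}\bigr)\ell(A_2),
\end{equation*}
which gives $\deg E_1 < m/(Q+1)$. The same bound holds for $E_2$. Now \eqref{eq:gonality} yields $\ell(E_1) = \ell(E_2) = 1$, so $Z$ is equal to $E_1 \boxplus E_2$. As $Z$ is invariant, so are $E_1$ and $E_2$. Their degrees are less than $m$, so they contain no free orbit. Thus $Z$ avoids $\cP_1 \times \cP_2$.

We may now view $V$ as a space of sections of $\cM = \cO\bigl((A_1 - E_1) \boxplus (A_2 - E_2)\bigr)$ that vanish on $S$ and have no fixed component. Over $\Fbar$, choose two of them whose zero divisors have no common component. Their common zeros form a finite scheme $W \supseteq S$, and its ideal sheaf has the Koszul resolution
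\begin{equation*}
    0 \to \cM^{-2} \to \cM^{-1} \oplus \cM^{-1} \to \mathcal{I}_W \to 0.
\end{equation*}
Tensor it with $\cN = \cO(3A_1 \boxplus 3A_2)$. The bundles $\cN \otimes \cM^{-1}$ and $\cN \otimes \cM^{-2}$ come from the divisors $2A_i + E_i$ and $A_i + 2E_i$, so by (T2) they have no higher cohomology. It follows that $H^1(\mathcal{I}_W \otimes \cN) = 0$. Therefore $H^0(\cN)$ maps onto $H^0(\cN|_W)$, which maps onto the functions on $S$.
\end{proof}

\subsection{The Pole Number Table}

For $0 \leq j \leq 2s$, let $\mathcal{W}_j \subseteq \F_Q^\Omega$ be the $\F_Q$-span of the twisted products $f \star g^{q^j}$ with $f, g \in \widehat{\cC}$. We may study these products along either curve by fixing a point on the other one. \Cref{tab:poles} lists the resulting bounds. Each row contains a useless entry, but every column contains an entry of size at most $q^{-s/2}$. Accordingly, we set
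\begin{equation*}
    \eta = 6c\,q^{-s/2}.
\end{equation*}

\begin{table}[t]
    \centering
    \begin{tabular}{c|ccccccc}
        $j$ & $0$ & $\cdots$ & $s$ & $\cdots$ & $3s/2$ & $\cdots$ & $2s$ \\ \hline
        $Y_1$ & $q^{-s}$ & $\cdots$ & $1$ & $\cdots$ & $q^{-s/2}$ & $\cdots$ & $q^{-s}$ \\
        $Y_2$ & $q^{-2s}$ & $\cdots$ & $q^{-s}$ & $\cdots$ & $q^{-s/2}$ & $\cdots$ & $1$
    \end{tabular}
    \caption{The pole number table of a twin pair, for even $s$. Up to a Frobenius power, $f \star g^{q^j}$ is given on $\cP_i$ by a function with at most $6c\lvert \cP_i \rvert$ times the displayed entry many poles.}
    \label{tab:poles}
\end{table}

\begin{lemma}\label{lem:count}
Suppose that $1/m \leq \eta \leq 1/2$. Then $d(\mathcal{W}_j) \geq m/2$, and $\mathcal{W}_j$ contains at most $2^Q Q^{4\eta w}$ words of weight at most $w$, for all $w$.
\end{lemma}

\begin{proof}
Suppose first that $j \leq 3s/2$. Choose one point $P$ from each orbit in $\cP_1$. The sets $\{P\} \times \cP_2$ map injectively to $\Omega$ and partition it into at most $Q$ blocks. On each block, $\mathcal{W}_j$ restricts to a subcode of $\cC_\cL(\cP_2, 3(1 + q^j)A_2)$. By (T3), this divisor has degree at most $6cq^{j - 2s}\lvert \cP_2 \rvert \leq \eta \lvert \cP_2 \rvert$.

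Suppose next that $j > 3s/2$, and partition $\Omega$ in the same way into blocks $\cP_1 \times \{P\}$. The code $\cC_\cL(\cP_1, 3A_1)$ has a basis with entries in $\F_h$, so it is closed under $g \mapsto g^h$. We have
\begin{equation*}
    \bigl(f \star g^{q^j}\bigr)^{q^{2s-j}} = f^{q^{2s-j}} \star g^h.
\end{equation*}
Hence, after applying a field automorphism to all symbols, $\mathcal{W}_j$ restricts on each block to a subcode of $\cC_\cL(\cP_1, 3(1 + q^{2s-j})A_1)$. This divisor has degree at most $6cq^{s-j}\lvert \cP_1 \rvert \leq \eta \lvert \cP_1 \rvert$.

In both cases the blocks have a common length $n' \geq m$. The restricted codes have dimension at most $\eta n' + 1 \leq 2\eta n'$ and minimum distance at least $n'/2$. A word of weight at most $w$ is therefore nonzero on at most $2w/n'$ blocks. There are at most $2^Q$ choices for these blocks and at most $Q^{2\eta n'}$ choices on each of them.
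\end{proof}

\subsection{Descent to the Base Field}

Let $\Tr$ be the trace from $\F_Q$ to $\F_q$. For $a \in (\F_Q^\times)^\Omega$, we define the $\F_q$-linear code
\begin{equation*}
    \cC_a = \bigl\{ (\Tr(a_\omega f_\omega))_{\omega \in \Omega} \mid f \in \widehat{\cC} \bigr\}.
\end{equation*}

\begin{theorem}\label{thm:descent}
Suppose that
\begin{equation}\label{eq:s}
    6144\,c\,s(2s+1)\ln q \leq q^{s/2}.
\end{equation}
Then $d(\cC_a^\perp) \geq m/(Q+1)$ for every $a$. If $a$ is uniformly random, then $d(\cC_a^{\star 2}) > m/16$ with probability tending to $1$ as $m \to \infty$ for fixed $q$, $s$ and $c$.
\end{theorem}

\begin{proof}
The first claim follows from \cref{thm:dual}, since each map $x \mapsto \Tr(a_\omega x)$ is onto $\F_q$.

Every word of $\cC_a^{\star 2}$ has the form $(\Phi_\omega(a_\omega))_\omega$, where
\begin{equation*}
    \Phi_\omega(x) = \sum_k \Tr(x f_{k,\omega})\Tr(x g_{k,\omega}), \qquad f_k, g_k \in \widehat{\cC}.
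\end{equation*}
The set of possible families $\Phi = (\Phi_\omega)_\omega$ does not depend on $a$. Put
\begin{equation*}
    F_0 = \sum_k f_k \star g_k, \qquad F_j = \sum_k \bigl(f_k \star g_k^{q^j} + g_k \star f_k^{q^j}\bigr) \quad (0 < j < 4s).
\end{equation*}
Expanding the traces gives
\begin{equation*}
    \Phi_\omega(x) = \sum_{0 \leq i \leq i' < 4s} F_{i'-i,\omega}^{\,q^i}\, x^{q^i + q^{i'}}.
\end{equation*}
The exponents of $x$ are distinct integers between $2$ and $Q$, so these monomials are linearly independent as functions on $\F_Q$. Moreover, $F_{4s-j}^{\,q^j} = F_j$. Thus $\Phi$ is determined by the words $F_j \in \mathcal{W}_j$ with $0 \leq j \leq 2s$. The support of $\Phi$, meaning the set of $\omega$ for which $\Phi_\omega$ is not the zero function, is the union of their supports.

Condition \eqref{eq:s} gives $\eta \leq 1/2$, so \cref{lem:count} applies for large $m$. A nonzero $\Phi$ has support of some size $w \geq m/2$. By \eqref{eq:s}, the number of $\Phi$ with support of size $w$ is at most
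\begin{equation*}
    \bigl(2^Q Q^{4\eta w}\bigr)^{2s+1} \leq 2^{Q(2s+1)} e^{w/64}.
\end{equation*}

Each $\Phi_\omega$ is a quadratic form over $\F_q$. If it is not the zero function, then it is nonzero on at least a quarter of $\F_Q$ by the minimum distance of Reed--Muller codes. As $\Phi_\omega(0) = 0$, the same holds on $\F_Q^\times$. By Hoeffding's inequality, $(\Phi_\omega(a_\omega))_\omega$ has weight at most $w/8$ with probability at most $e^{-w/32}$. The probability that this happens for some nonzero $\Phi$ is at most $2^{Q(2s+1)}\sum_{w \geq m/2} e^{-w/64}$, which tends to zero.
\end{proof}

\section{Construction of the TwinCurve Codes}\label{sec:construction}

It remains to construct twin pairs of arbitrarily large order with a constant $c$ that does not depend on $s$.

\subsection{The Group}

Let $n \geq 3$ and $R = \F_h[T]/(T^n)$. Let $\Gamma_j$ be the group of matrices in $\SL_2(R)$ that are congruent to $I$ modulo $T^j$. For $1 \leq j < n$, the quotient $\Gamma_j/\Gamma_{j+1}$ is the additive group of matrices of trace zero over $\F_h$. We take $\Gamma = \Gamma_1$, a $p$-group of order $m = h^{3(n-1)}$. Write
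\begin{equation*}
    e_+(x) = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}, \quad
    e_-(x) = \begin{pmatrix} 1 & 0 \\ x & 1 \end{pmatrix}, \quad
    e_0(x) = \begin{pmatrix} 1 + x & -x \\ x & 1 - x \end{pmatrix}, \quad
    \Delta(t) = \begin{pmatrix} t & 0 \\ 0 & t^{-1} \end{pmatrix}.
\end{equation*}

Consider a matrix of determinant one of the form
\begin{equation*}
    \gamma = I + T\begin{pmatrix} a_1 & b_1 \\ c_1 & -a_1 \end{pmatrix} + T^2\begin{pmatrix} * & b_2 \\ c_2 & * \end{pmatrix} + \cdots
\end{equation*}
with coefficients in any commutative $\F_p$-algebra. We define
\begin{equation*}
    \Psi(\gamma) = \begin{cases}
        (a_1, b_1, c_1) & \text{if $p$ is odd}, \\
        (a_1, b_1, c_1, b_2 + a_1b_1, c_2 + a_1c_1) & \text{if $p = 2$},
    \end{cases}
\end{equation*}
and let $k \in \{3, 5\}$ be the number of coordinates. The coefficient $b_2$ of $\gamma\gamma'$ is $b_2 + b_2' + a_1b_1' - b_1a_1'$, and similarly for $c_2$. It follows that $\Psi(\gamma\gamma') = \Psi(\gamma) + \Psi(\gamma')$. In particular, the matrix
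\begin{equation*}
    \beta(x_1, \dots, x_5) = e_0(Tx_1)\, e_+\bigl(T(x_2 + x_1) + T^2(x_4 + x_1^2)\bigr)\, e_-\bigl(T(x_3 - x_1) + T^2(x_5 + x_1^2)\bigr)
\end{equation*}
satisfies $\Psi(\beta(x_1, \dots, x_5)) = (x_1, \dots, x_k)$. Its entries have degree at most $5$ in the $x_i$.

\begin{lemma}\label{lem:group}
The following hold.
\begin{enumerate}
    \item The group generated by $e_+(TR)$ and $e_-(TR)$ contains $\Gamma_2$.
    \item Every homomorphism $\Gamma \to \F_p$ has the form $\gamma \mapsto \Tr_{\F_h/\F_p}(\lambda \cdot \Psi(\gamma))$ with $\lambda \in \F_h^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $t = 1 + xy$ we have $e_+(x)e_-(y) = e_-(y/t)\Delta(t)e_+(x/t)$. So the group in the first claim contains $\Delta(1 + T^2R)$. Every element of $\Gamma_2$ lies in $e_-(T^2R)\Delta(1 + T^2R)e_+(T^2R)$, which proves that claim.

Since $\Psi$ maps $\Gamma$ onto $\F_h^k$, the second claim follows if $\ker \Psi$ lies in the commutator subgroup $\Gamma'$. Let $\kappa = 2$ for odd $p$ and $\kappa = 3$ for $p = 2$. The identity $[\Delta(t^{\pm 1}), e_\pm(x)] = e_\pm((t^2 - 1)x)$ with $t = 1 + T$ shows that $\Gamma'$ contains $e_\pm(T^\kappa R)$. Furthermore,
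\begin{equation*}
    [e_+(x), e_-(y)] = \begin{pmatrix} 1 + xy + x^2y^2 & -x^2y \\ xy^2 & 1 - xy \end{pmatrix}.
\end{equation*}
Taking $x \in T\F_h$ and $y = T^{j-1}$ gives all diagonal elements of $\Gamma_j/\Gamma_{j+1}$ for $j \geq 2$. Hence $\Gamma'$ contains $\Gamma_\kappa$ and every element of $\Gamma_2$ that is diagonal modulo $T^3$. These elements include $\ker \Psi$.
\end{proof}

\subsection{A Curve of $p$-Rank Zero}

\begin{proposition}\label{prop:first}
There is a Galois cover $Y_1 \to \PP^1$ over $\F_h$ with group $\Gamma$ in which the $r$ points $z \in \F_r$ split completely and $z = \infty$ is totally ramified. The curve $Y_1$ has $p$-rank zero and genus $g_1 \leq 100pm + 1$.
\end{proposition}

\begin{proof}
Choose $\xi \in \F_h \setminus \F_r$ and put
\begin{equation*}
    x_i = z^{1 + (2i-2)p} + \xi z^{1 + (2i-1)p} \quad (1 \leq i \leq 5), \qquad B(z) = \beta(x_1, \dots, x_5).
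\end{equation*}
The entries of $B$ and $B^{-1}$ have degree at most $b = 50p$ in $z$. We apply \cref{lem:lang} over $K = \F_h(z)$ to
\begin{equation*}
    M = B(z^r)B(z)^{-1}.
\end{equation*}
Since $\det M = 1$, we have $\det X \in 1 + TR$, and we may normalize $X$ so that $\det X = 1$. The Galois group $G$ is then a subgroup of $\Gamma$. The extension is unramified outside $\infty$. The points $z \in \F_r$ split completely, because $M = I$ there. In particular, $K(X)$ is the function field of a curve $Y_1$ over $\F_h$.

\emph{The Galois group.} Suppose that $G \neq \Gamma$. As $\Gamma$ is a $p$-group, some nonzero homomorphism $\Gamma \to \F_p$ vanishes on $G$. Let $\lambda \neq 0$ be its vector from \cref{lem:group}, and put
\begin{equation*}
    \varphi(z) = \sum_{i=1}^k \lambda_i x_i = \sum_d \varphi_d z^d, \qquad \theta = \sum_{0 \leq i < \log_p h} (\lambda \cdot \Psi(X))^{p^i}.
\end{equation*}
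We have $\Psi(X\gamma) = \Psi(X) + \Psi(\gamma)$, so $\theta$ is fixed by $G$ and lies in $K$. From $\Psi(X)^{(h)} - \Psi(X) = \Psi(M)$ we get $\theta^p - \theta = \varphi(z^r) - \varphi(z)$. Since $\varphi_d z^{rd} = (\varphi_d^r z^d)^r$, the polynomial $\sum_d (\varphi_d^r - \varphi_d)z^d$ also has the form $\theta_1^p - \theta_1$ with $\theta_1 \in K$. All its exponents are prime to $p$, so it must be zero. Thus $\lambda_i$ and $\lambda_i\xi$ lie in $\F_r$ for every $i$, which forces $\lambda = 0$. This contradiction shows that $G = \Gamma$.

\emph{The $p$-rank.} If an inertia group over $\infty$ were a proper subgroup of $\Gamma$, it would lie in a normal subgroup of index $p$. This would give a nontrivial unramified cover of $\PP^1$ over $\Fbar$. Hence $\infty$ is totally ramified, and the $p$-rank is zero by \cref{thm:DS}.

\emph{The genus.} Let $\widetilde{B}$ be obtained from $B$ by raising the constants in $\F_h$ to the power $r$, leaving $z$ and $T$ fixed. Then $\widetilde{B}^{(r)} = B(z^r)$. Setting $U = \widetilde{B}^{-1}X^{(r)}$, we see that $X^{(h)} = MX$ is equivalent to
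\begin{equation*}
    X^{(r)} = \widetilde{B}\,U, \qquad U^{(r)} = B^{-1}X.
\end{equation*}
This is a system $\mathbf{x}^{(r)} = H\mathbf{x}$ in the $8n$ coefficients of $X$ and $U$, and its solutions generate $K(X)$. The entries of $H$ and $H^{-1}$ are polynomials in $z$ of degree at most $b$. By \cref{lem:different} with $u = 1/z$, the different exponent over $\infty$ is at most $(4b + 2)m$. The Hurwitz formula gives $2g_1 - 2 \leq 4bm$.
\end{proof}

\subsection{An Ordinary Curve}

\begin{proposition}\label{prop:second}
There is a Galois cover $Y_2 \to \PP^1$ over $\F_Q$ with group $\Gamma$ in which the $h^2 - h$ points $y \in \F_Q \setminus \F_h$ split completely. The curve $Y_2$ is ordinary and has genus $g_2 \leq hm$.
\end{proposition}

\begin{proof}
Recall that $Q = h^2$. The matrix
\begin{equation*}
    \Pi(y) = \frac{1}{y^h - y}\begin{pmatrix} y^h & -1 \\ y^{h+1} & -y \end{pmatrix}
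\end{equation*}
is the projection onto the line spanned by $(1, y)^{\mathsf T}$ along the line spanned by $(1, y^h)^{\mathsf T}$. Choose $\nu \equiv 1 \pmod T$ in $\F_Q[T]/(T^n)$ with $\nu^{(h)}\nu = (1 - T)^{-1}$. This can be done one coefficient at a time, as the trace from $\F_Q$ to $\F_h$ is onto. We apply \cref{lem:lang} over $\F_Q(y)$ to
\begin{equation*}
    M = \nu\,(I - T\Pi).
\end{equation*}
At a point of $\F_Q \setminus \F_h$ the two lines are exchanged by the $h$th power map. Hence $\Pi^{(h)} = I - \Pi$ and $M^{(h)}M = \nu^{(h)}\nu(1 - T)I = I$ at such a point, so it splits completely. We obtain a curve $Y_2$ over $\F_Q$, unramified outside $\PP^1(\F_h)$. Its Galois group $G$ is generated by the inertia groups, since $\PP^1$ has no nontrivial unramified cover over $\Fbar$.

\emph{Ramification over $y = 0$.} Let $\Lambda = \Fbar[[y]][T]/(T^n)$ and write $I - T\Pi = (m_{ij})$. Then $m_{11}, m_{22} \in 1 + T\Lambda$ are congruent to $1$ and $1 - T$ modulo $y$, while $m_{12} = T/(y^h - y)$ and $m_{21} \in Ty^h\Lambda$. The map
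\begin{equation*}
    w \mapsto m_{22}^{-1}\bigl(w^{(h)}(m_{11} + m_{12}w) - m_{21}\bigr)
\end{equation*}
is a $y$-adic contraction of $Ty^h\Lambda$. Its fixed point $w$ satisfies
\begin{equation*}
    (I - T\Pi)\,e_-(w) = e_-(w^{(h)})\begin{pmatrix} \mu_1 & m_{12} \\ 0 & \mu_2 \end{pmatrix}, \qquad \mu_1 = m_{11} + m_{12}w, \quad \mu_2 = m_{22} - w^{(h)}m_{12}.
\end{equation*}
Here $\mu_1, \mu_2 \in 1 + T\Lambda$ are again congruent to $1$ and $1 - T$ modulo $y$. Every equation $x^h - x = f$ with $f \in \Fbar[[y]]$ is solvable in $\Fbar[[y]]$. So there are $t_i \in 1 + T\Lambda$ with $t_i^{(h)} = \nu\mu_i t_i$. The matrix $X_0 = e_-(w)\diag(t_1, t_2)\,e_+(x)$ then solves $X_0^{(h)} = MX_0$ provided that $x \equiv 0 \pmod T$ satisfies
\begin{equation*}
    x^{(h)} - x = \frac{m_{12}t_2}{\mu_1 t_1} \in -\frac{T\epsilon}{y} + T\Lambda,
\end{equation*}
where $\epsilon = \sum_i \epsilon_i T^i$ is the value of $t_2/t_1$ at $y = 0$.

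We have $\epsilon^{(h)} = (1 - T)\epsilon$, that is, $\epsilon_0 = 1$ and $\epsilon_i^h - \epsilon_i = -\epsilon_{i-1}$. As the map $t \mapsto t^h - t$ is $\F_h$-linear, it follows by induction that the $\epsilon_i$ are linearly independent over $\F_h$. The inertia group acts on $x$ by translations from $TR$. A nontrivial character of $TR$ corresponds to an Artin--Schreier equation whose right-hand side has polar part $-\sum_{i \leq n-2} \lambda_i\epsilon_i/y$, with $\lambda_i \in \F_h$ not all zero. This is a simple pole, so the character is nontrivial on the inertia group and has conductor exponent $2$. Hence the inertia group, computed with $X_0$, is all of $e_+(TR)$. Its order is $e = h^{n-1}$, and the different exponent is $2(e - 1)$ by the conductor--discriminant formula.

\emph{The Galois group.} Identify $y$ with the line spanned by $(1, y)^{\mathsf T}$. Then $\Pi(\gamma y) = \gamma\Pi(y)\gamma^{-1}$ for $\gamma \in \GL_2(\F_h)$, so the same analysis applies at every $P \in \PP^1(\F_h)$. The group $e_+(TR)$ is the stabilizer of $(1, 0)^{\mathsf T}$ in $\Gamma$. A local solution congruent to $I$ differs from $X$ by a matrix over $R$ congruent to $I$. Therefore an inertia group over $P$ is the stabilizer in $\Gamma$ of a vector $\mathbf{v}_P \in R^2$ whose reduction modulo $T$ spans the line $P$. In particular, $G \subseteq \Gamma$.

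In the basis $\mathbf{v}_0, \mathbf{v}_\infty$, two of these groups are $e_+(TR)$ and $e_-(TR)$. As $\Gamma_2$ is normal in $\GL_2(R)$, \cref{lem:group} gives $\Gamma_2 \subseteq G$. Modulo $\Gamma_2$, the groups over $0$, $\infty$ and $1$ are $e_+(T\F_h)$, $e_-(T\F_h)$ and $e_0(T\F_h)$, which generate $\Gamma/\Gamma_2$. Thus $G = \Gamma$.

\emph{The genus.} The Hurwitz formula gives
\begin{equation*}
    g_2 = 1 + m\bigl(-1 + (h + 1)(1 - 1/e)\bigr) \leq hm.
\end{equation*}
By \cref{thm:DS}, this is also the $p$-rank.
\end{proof}

\subsection{The Codes}

Let $\cP_1$ and $\cP_2$ be the sets of points above the split points in \cref{prop:first,prop:second}. They consist of $r$ and $h^2 - h$ free orbits, which gives (T1). Let $P_\infty$ be the unique pole of $z$ on $Y_1$, so that $(z)_\infty = mP_\infty$, and put
\begin{equation*}
    c = 200p + 3, \qquad A_1 = cmP_\infty, \qquad A_2 = (2h + 1)(y)_\infty.
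\end{equation*}
These divisors are invariant and avoid $\cP_1$ and $\cP_2$. The genus bounds give (T2). Condition (T3) holds because $\deg A_1 = c\lvert \cP_1 \rvert/r$ and $(2h + 1)/(h - 1) \leq 5 \leq c$. Finally, (T4) holds because $Y_1$ has $p$-rank zero and $Y_2$ is ordinary.

We thus have a twin pair for every $n \geq 3$, and we call the resulting codes $\cC_a$ the \emph{TwinCurve codes}. Their length is $N = r(h^2 - h)m < r^5m$. As $c$ does not depend on $s$, condition \eqref{eq:s} holds for all large $s$. Fix such an $s$ and let $n \to \infty$. Since $Q \geq 16$, \cref{thm:descent} allows us to apply \cref{lem:four} with $d = \lceil m/(Q+1) \rceil$ for almost all $a$. For large $m$ we have $d - 1 \geq m/(2Q) \geq N/(2r^9)$. This proves our main result.

\begin{theorem}[TwinCurve codes]\label{thm:main}
Let $q$ be a power of the prime $p$, and let $s \geq 1$ satisfy \eqref{eq:s} with $c = 200p + 3$. For every sufficiently large $n$ there is a linear code $\cC$ over $\F_q$ of length $N = q^{3s}(q^{2s} - 1)q^{6s(n-1)}$ such that each of
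\begin{equation*}
    \cC, \qquad \cC^\perp, \qquad \cC^{\star 2}, \qquad (\cC^{\star 2})^\perp
\end{equation*}
has rate and relative minimum distance at least $\frac{1}{2}q^{-9s}$. In particular, over every finite field there is an asymptotically good family of codes whose duals and squares are asymptotically good.
\end{theorem}

\section{Comparison}\label{sec:comparison}

\Cref{tab:comparison} compares \cref{thm:main} with the earlier constructions of codes of positive rate. Over the smallest fields, each of them loses one of the two distances that we need.

\begin{table}[t]
    \centering
    \begin{tabular}{l|c|ccc}
        Construction & Fields & $d(\cC)$ & $d(\cC^\perp)$ & $d(\cC^{\star 2})$ \\ \hline
        Random codes \cite{ccmz} & all $q$ & $\Omega(N)$ & $\Omega(N)$ & $1$ \\
        AG codes \cite{cc,ccx} & $q = 8, 9$ and $q \geq 16$ & $\Omega(N)$ & $\Omega(N)$ & $\Omega(N)$ \\
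        Concatenated AG codes \cite{rand13} & all $q$ & $\Omega(N)$ & $O(1)$ & $\Omega(N)$ \\
        TwinCurve codes & all $q$ & $\Omega(N)$ & $\Omega(N)$ & $\Omega(N)$
    \end{tabular}
    \caption{Minimum distances of families of codes of length $N$ and positive rate.}
    \label{tab:comparison}
\end{table}

Better curves over $\F_q$ would not close this gap for the classical method. On a curve of genus $g$ with $N$ evaluation points, that method asks that $D - S$ is nonspecial and that $\ell(2D - \cP + S) = 0$ for all small sets $S \subseteq \cP$. The first condition forces $\deg D \geq g - 1 + \lvert S \rvert$, and the second forces $2\deg D - N + \lvert S \rvert \leq g - 1$. If $\lvert S \rvert$ is linear in $N$, then $N/g$ must stay above a constant larger than $1$. The Drinfeld--Vl{\u a}du{\c t} bound $\limsup N/g \leq \sqrt{q} - 1$ rules this out for $q \leq 4$.

\begin{remark}
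The quotient by $\Gamma$ is needed. On the full product $\cP_1 \times \cP_2$, a line has only $O(\sqrt{N})$ points and supports dual codewords. In the quotient, each line has a constant fraction of all the points. Condition (T4) then excludes other curves of small degree, such as the diagonal that would be present if the two curves were equal.
\end{remark}

\begin{remark}
Where the classical constructions apply, their constants are far better than ours. For $q = 2$, condition \eqref{eq:s} holds with $s = 68$, and \cref{thm:main} guarantees rates and relative distances of only $2^{-613}$. We have made no attempt to optimize this value.
\end{remark}

\section{Conclusions}

We have shown that a linear code, its dual and its square can be asymptotically good at the same time over every finite field, including $\F_2$. The pole number table of two curves controls all the twisted products created by the trace, and the difference between their $p$-ranks controls the dual distance. Two questions are left open by our argument. The curves and the code over $\F_Q$ are given by explicit equations, but the multipliers $a_\omega$ are random, and it would be useful to choose them deterministically. Also, two rows of the table do not suffice for the twists that occur in a product of three traces, so we do not know whether the cube can be made good together with the dual over $\F_2$.

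\end{document}
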